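# Exact Exponential Tails of a Passive Scalar Advected by the Stochastic Navier–Stokes Equations in the Batchelor Regime

Claude

*Autonomous unpublished manuscript*

## Abstract

A randomly forced passive scalar in a smooth chaotic flow is expected to have a one-point distribution with a Gaussian core and exponential tails. This law was predicted in the 1990s by arguments that replace the velocity with a linear field, while rigorous results on such tails have concerned exactly solvable models. Here the law is proved, with exact constants, for advection by the two-dimensional Navier–Stokes equations with nondegenerate random forcing and any fixed viscosity. The scalar is injected at a scale that is small compared with the domain and large compared with the diffusive scale. One rate function describes the core, the tails and the crossover between them. It is given explicitly by the moment Lyapunov function of the flow. Conditioned on the velocity the scalar is Gaussian, so the problem reduces to the large deviations of its conditional variance. These are bounded above by a two-particle occupation time and below by steering the stretching along one trajectory, and the two bounds match.

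## 1. Introduction

The advection–diffusion equation describes heat, dye and pollutants carried by a fluid. Even when the source is Gaussian, the measured distribution of such a scalar is often far from Gaussian. Exponential tails are a standard signature of this intermittency [11], and they have been observed in smooth two-dimensional laboratory flows [13].

On the torus $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, consider

$$dg+u\cdot\nabla g\,dt=\kappa\Delta g\,dt+dF. \tag{1}$$

The velocity $u$ is random and incompressible. The source $F$ is Gaussian and white in time, with correlation length $\ell$ and pointwise variance $\chi$ per unit time. Put

$$\mathrm{Pe}=\ell/\sqrt\kappa,\qquad L=\log \mathrm{Pe}.$$

The Batchelor regime considered here is $\sqrt\kappa\ll\ell\ll1$. In this regime the velocity is smooth on all scales between injection and dissipation.

Shraiman and Siggia [17] and Chertkov, Falkovich, Kolokolov and Lebedev [10] predicted that the stationary value of $g$ has a Gaussian core of variance proportional to $L$, followed by exponential tails. Further derivations appear in [1, 7]. These works treat the velocity as linear in space. This removes both the curvature of the flow and the return of particles that have separated. Rigorous results on non-Gaussian tails are available for models based on random shears, where the equation can be solved explicitly [8, 14, 15, 18].

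For the stochastic Navier–Stokes equations, Bedrossian, Blumenthal and Punshon-Smith proved Lagrangian chaos, exponential mixing, enhanced dissipation and a cumulative form of Batchelor's spectrum [3–6]. The spectrum is a second-moment statement, and the mixing rates in these papers are not sharp. The predicted tail law does not appear to have been proved for any Navier–Stokes velocity.

In this article the tail law is established for the two-dimensional model of [3–6]. Let $A_t$ be the Jacobian matrix of the flow along a particle path, and let $\lambda_1>0$ be its top Lyapunov exponent. Define

$$\gamma(p)=-\lim_{n\to\infty}\frac1n\log\mathbb E\|A_n\|^{-p}\quad(0\le p\le1),\qquad J(a)=\max_{0\le p\le1}\Big(a\sqrt{2\gamma(p)}-p\Big). \tag{2}$$

The main result, Proposition 6, states that as $\ell\to0$ and $\mathrm{Pe}\to\infty$, at arbitrary relative speeds,

$$-\log\mathbb P\big(|g|>\sqrt\chi\,h\big)=(1+o(1))\,L\,J(h/L)\qquad\text{for }\sqrt L\ll h\le \mathrm{Pe}^{1/6}. \tag{3}$$

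For $h\ll L$, the right side is asymptotic to $\lambda_1h^2/(2L)$. For $h\gg L$, it is asymptotic to $h\sqrt{2\gamma(1)}$. The exponential slope therefore does not depend on the diffusivity or on the scale and shape of the source.

Several ingredients come from earlier work. Writing a law as an average of Gaussians over the paths of the driving variables is standard for conditionally Gaussian systems; see [9, Proposition 1] and [15]. The interpretation of the conditional variance as a stretching time is due to [1, 10, 17]. Negative powers of the distance between two particles serve as Lyapunov functions in [2, 4, 5].

The new step is a two-particle estimate at the sharp rate, with independent molecular noises and all returns included. It is paired with a lower bound that survives the curvature of the flow.

Section 2 describes the model and the published results that are used. Section 3 proves the two bounds and combines them. Section 4 gives consequences, and Section 5 discusses the scope of the result. Two technical propositions are proved in the appendices.

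## 2. A Conditionally Gaussian Passive Scalar Stirred by a Random Navier–Stokes Flow

*The velocity.* Fix $\nu>0$. Let $u$ be the mean-zero solution of

$$du+(u\cdot\nabla u+\nabla\Pi)\,dt=\nu\Delta u\,dt+\sum_{k\ne0}q_ke_k\,dW_k,\qquad\nabla\cdot u=0. \tag{4}$$

Here $(e_k)$ is the real divergence-free Fourier basis, the $W_k$ are independent Brownian motions, and $|q_k|\asymp|k|^{-\alpha}$ with $\alpha>5$. Fix $\alpha-2<\sigma'<\sigma<\alpha-1$, so that $H^\sigma\subset C^2$. Equation (4) has a unique stationary measure $\mu$ on $H^\sigma$.

Let $\dot x_t=u_t(x_t)$. Let $A_{s,t}\in SL_2(\mathbb R)$ be the Jacobian of the flow from time $s$ to time $t$ along this path, and put $A_t=A_{0,t}$. For a direction $v\in\mathbb P^1$, represented by a unit vector, set

$$v_t=\frac{A_tv}{|A_tv|},\qquad S_t=\log|A_tv|,\qquad\Gamma_t=\int_0^t\|\nabla u_s\|_\infty\,ds.$$

Then $|S_t|\le\Gamma_t$, and $Z_t=(u_t,x_t,v_t)$ is a Markov process with kernel $P_t$. A subscript on $\mathbb E$ or $\mathbb P$ specifies the initial state. Without a subscript, $u$ is stationary on the whole time axis, and initial positions and directions are independent and uniform. Constants $C$ never depend on $\kappa$ or $\ell$.

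Let $U_{s,t}$ be the solution operator of (1) with $F=0$. The following four published results are used.

**(A1) Moments [4].** Let $V(u)=(1+\|u\|_{H^\sigma}^2)^\beta\exp(\eta\|\nabla u\|_{L^2}^2)$. There is $c_0>0$ such that, for all $\beta,m\ge0$, all $0<s<3$ and all small $\eta>0$,

$$\mathbb E_u\Big[\exp\Big(m\int_0^1\|u_t\|_{H^s}dt\Big)\sup_{t\le1}V(u_t)^{\exp(c_0t)}\Big]\le CV(u).$$

**(A2) Regularity [3, 4].** For every $t>0$, the kernel $P_t$ is strong Feller on $H^{\sigma'}\times\mathbb T^2\times\mathbb P^1$. From every starting point it gives positive mass to every nonempty open set.

**(A3) Chaos [3].** The limit $\lambda_1=\lim n^{-1}\mathbb E\log\|A_n\|$ is positive.

**(A4) Enhanced dissipation [5].** There is $c_1>0$ such that, for $0<\kappa\le1$ and mean-zero $f$,

$$\mathbb E\|U_{0,t}f\|_{L^2}^2\le C\kappa^{-2}e^{-c_1t}\|f\|_{L^2}^2.$$

Put $b=e^{-c_0}$. Fix $\beta$ so large that $\|u\|_{C^2}\le CV^{1-b}$, and $\eta$ so small that (A1) applies to both $V$ and $V^2$. Jensen's inequality, the Markov property and the Cauchy–Schwarz inequality give, for integers $N\ge1$ and $k=1,2$,

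$$\begin{aligned}\mathbb E_u\big[e^{m\Gamma_N}V(u_N)^k\big]&\le C_{m,N}V(u)^{kb},\\ \mathbb E_u\Big[e^{m\Gamma_N}V(u_N)\Big(1+\sup_{t\le N}\|u_t\|_{C^2}\Big)\Big]&\le C_{m,N}V(u).\end{aligned} \tag{5}$$

In particular $\int V^2d\mu<\infty$. The sets $K_R=\{V\le R\}\times\mathbb T^2\times\mathbb P^1$ are compact in the topology of (A2). Fix $K=K_{R_0}$ with $\mu(V\le R_0)>0$.

*The scalar.* Let $\varphi$ be smooth and supported in $\{|x|\le1/2\}$, with $\int\varphi=0$ and $\int\varphi^2=1$. Put $c(r)=\int\varphi(x)\varphi(x+r)\,dx$. Then $|c|\le c(0)=1$, and $c$ vanishes outside the unit disc. For $\sqrt\kappa\le\ell\le1/4$, let $F$ be a Wiener process independent of $u$, with spatial covariance $\chi\,c((y-y')/\ell)$. By linearity it suffices to treat $\chi=1$.

Let $\pi_{s,t}(y,x)$ be the transition density of

$$dX_t=u_t(X_t)\,dt+\sqrt{2\kappa}\,dB_t. \tag{6}$$

By incompressibility, $U_{s,t}f(x)=\int f(y)\pi_{s,t}(y,x)\,dy$, and $\pi_{s,t}$ has integral one in each variable. Nash's estimate [16] holds uniformly over divergence-free drifts:

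$$\pi_{s,t}\le\frac{C}{\kappa(t-s)}\qquad\text{when }\kappa(t-s)\le1. \tag{7}$$

From now on, $g$ denotes the stationary solution $\int_{-\infty}^tU_{s,t}\,dF_s$ evaluated at an independent uniform point $x$. Its law does not depend on $t$. Given $u$ and $x$, it is centered Gaussian with variance

$$\Sigma=\int_{-\infty}^tQ_{s,t}(x)\,ds,\qquad Q_{s,t}(x)=\iint\pi_{s,t}(y,x)\,\pi_{s,t}(y',x)\,c\Big(\frac{y-y'}{\ell}\Big)dy\,dy'. \tag{8}$$

Equivalently, $Q_{s,t}(x)=\int|U_{s,t}\varphi_z(x)|^2dz$, where $\varphi_z=\ell^{-1}\varphi((\cdot-z)/\ell)$ has mean zero and norm one in $L^2$. Hence $0\le Q_{s,t}\le1$. Let $\Sigma^{(T)}$ be the part of $\Sigma$ coming from $s\in[t-T,t]$. By (A4),

$$\mathbb E\big[\Sigma-\Sigma^{(T)}\big]\le C\kappa^{-2}e^{-c_1T}. \tag{9}$$

*The stretching statistics.* The required properties of $\gamma$ are proved in Appendix A.

**Proposition 1.** *The limit $\gamma$ in (2) exists. It extends to a real analytic, strictly concave function on $\mathbb R$ with*

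$$\gamma(0)=0,\qquad\gamma'(0)=\lambda_1,\qquad\gamma(p)=\gamma(2-p).$$

*For every real $p$ and all integers $n\ge0$,*

$$\mathbb E_z\big[e^{-pS_n}V(u_n)\big]\le C_pe^{-\gamma(p)n}V(u)\qquad\text{for all }z=(u,x,v), \tag{10}$$

$$\mathbb E_z\big[e^{-pS_n}1_K(Z_n)\big]\ge C_p^{-1}e^{-\gamma(p)n}\qquad\text{for }z\in K. \tag{11}$$

Thus $\gamma$ increases on $[0,1]$ and is maximal at $1$. The function

$$H(r)=\max_{p\in\mathbb R}\big(\gamma(p)-pr\big)$$

is finite and continuous on $(-\lambda_1,\lambda_1)$, and $H(0)=\gamma(1)$.

## 3. Matching Bounds for the Conditional Variance

### 3.1. Two-particle method for the upper bound

Let $X,X'$ solve (6) with the same velocity and independent Brownian motions $B,B'$. Let $d_t$ be their distance on the torus. The process $(u_t,X_t,X'_t)$ is Markov, and it preserves the product of $\mu$ with Lebesgue measure.

Fix $p\in(0,1)$ and $0<\theta<\gamma(p)$. Set

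$$q=2-p\in(1,2),\qquad\langle r\rangle=(\kappa+|r|^2)^{1/2},\qquad W(r)=\langle r\rangle^{-q}.$$

For a horizon $N$, put $Y=10e^{\Gamma_N}\big(1+\sup_{t\le N}(|B_t|+|B'_t|)\big)$. Gronwall's inequality, applied backward from time $t$, gives

$$\langle d_0\rangle\le Y\langle d_t\rangle\qquad(0\le t\le N). \tag{12}$$

The following estimate is proved in Appendix B.

**Proposition 2.** *There are an integer $N\ge1$ and a constant $C$, depending on $p$ and $\theta$, such that for all $\kappa\le1$ and all initial states,*

$$\mathbb E_{u,y,y'}\big[V(u_N)W(d_N)\big]\le\tfrac12e^{-\theta N}V(u)W(d_0)+CV(u).$$

It yields the exponential moments of the conditional variance.

**Proposition 3.** *Let $p\in(0,1)$ and $0<\theta<\gamma(p)$. There are $C$ and $\ell_0>0$ such that*

$$\mathbb Ee^{\theta\Sigma}\le C\,\mathrm{Pe}^{\,p}\qquad\text{whenever }\sqrt\kappa\le\ell\le\ell_0.$$

*Proof.* **Step 1: reduction to an occupation time.** Let $n$ be a multiple of $N$, and observe the scalar at time $n+1$. Start $X,X'$ independently and uniformly at time $0$, and put

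$$O_n=\int_0^n1\{d_s\le\ell\}\,ds.$$

Given $u$ and $x$, weight the law of $X$ by $\pi_{n,n+1}(X_n,x)$, and do the same for $X'$. The weighted laws are probability measures. Their marginals at time $s\le n$ are $\pi_{s,n+1}(\cdot,x)$.

By (8), $\Sigma^{(n+1)}-1$ is at most the weighted mean of $O_n$. Jensen's inequality and integration over $x$ give

$$\mathbb Ee^{\theta\Sigma^{(n+1)}}\le e^\theta\,\mathbb E\big[e^{\theta O_n}\Theta(X_n,X'_n)\big], \tag{13}$$

where

$$\Theta(y,y')=\int\pi_{n,n+1}(y,x)\,\pi_{n,n+1}(y',x)\,dx.$$

Note that $\iint\Theta=1$.

Write $\Gamma=\Gamma_{n+1}-\Gamma_n$ and $d=\operatorname{dist}(y,y')$. The images of $y$ and $y'$ under the deterministic flow are at least $e^{-\Gamma}d$ apart. Every $x$ is therefore at distance at least $e^{-\Gamma}d/2$ from one of them. A diffusing particle deviates from its deterministic image by at most $C\kappa e^{2\Gamma}$ in mean square. Apply Chebyshev's inequality to one factor in $\Theta$ and (7) to the other. This gives

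$$\Theta(y,y')\le Ce^{4\Gamma}\langle d\rangle^{-2}\le Ce^{4\Gamma}\kappa^{-p/2}W(d).$$

By (5), the conditional mean of $\Theta(X_n,X'_n)$ given the past up to time $n$ is at most $C\kappa^{-p/2}V(u_n)W(d_n)$.

**Step 2: expansion over time blocks.** Define a positive operator and a positive measure by

$$\begin{aligned}\mathcal Ff(u,y,y')&=\mathbb E_{u,y,y'}\big[e^{\theta O_N}f(u_N,X_N,X'_N)\big],\\ \omega(f)&=\mathbb E\big[(e^{\theta O_N}-1)f(u_N,X_N,X'_N)\big].\end{aligned}$$

If $O^{(i)}$ is the occupation time in the $i$th block of length $N$, then

$$e^{\theta O_n}=1+\sum_i\big(e^{\theta O^{(i)}}-1\big)\prod_{j>i}e^{\theta O^{(j)}}.$$

Stationarity and the Markov property turn (13) into

$$\mathbb Ee^{\theta\Sigma^{(n+1)}}\le C+C\kappa^{-p/2}\sum_{0\le j<n/N}\omega\big(\mathcal F^j(VW)\big). \tag{14}$$

On $\{O_N>0\}$, inequality (12) gives $\langle d_0\rangle\le2Y\ell$. Hence $1\{O_N>0\}\le(2Y\ell)^qW(d_0)$. Together with (5) and Proposition 2, this shows that

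$$\begin{aligned}\mathcal F(VW)&\le\tfrac12VW+CV,\\ \mathcal FV&\le\tfrac12V+C+C\ell^qVW,\\ \mathcal F1&\le1+C\ell^qVW.\end{aligned} \tag{15}$$

Under the stationary law, the initial separation is uniform and independent of $(u,B,B')$. Therefore

$$\omega(1)\le\omega(V)\le C\ell^2\,\mathbb E\big[Y^2V(u_N)\big]\le C\ell^2.$$

Splitting according to whether $d_N>\ell$, and using stationarity at time $N$, gives

$$\omega(VW)\le\ell^{-q}\omega(V)+C\int_{|r|\le\ell}|r|^{-q}dr\le C\ell^p.$$

**Step 3: summation.** Let $I_k,I'_k,I''_k$ be the sums over $0\le j\le k$ of $\omega(\mathcal F^jf)$, for $f=VW$, $V$ and $1$ respectively. They are finite. Put $I_{-1}=0$. Summing (15) gives

$$I_k\le C\ell^p+CI'_k,\qquad I'_k\le C\ell^2+CI''_k+C\ell^qI_k,\qquad I''_k\le C\sum_{j=0}^k\big(\ell^2+\ell^qI_{j-1}\big).$$

For small $\ell$, the term $C\ell^qI_k$ can be absorbed. Since $\ell^2=\ell^q\ell^p$,

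$$\ell^p+I_k\le C\ell^p+C\ell^q\sum_{j=-1}^{k-1}(\ell^p+I_j).$$

The discrete Gronwall inequality gives $I_k\le C\ell^pe^{C\ell k}$. By (14) and monotonicity in $T$,

$$\mathbb Ee^{\theta\Sigma^{(T)}}\le C\,\mathrm{Pe}^{\,p}e^{C\ell T}\qquad\text{for all }T\ge0. \tag{16}$$

**Step 4: the remote past.** For $s>0$, take $T=(\theta s+2\log\kappa^{-1})/c_1$. Note that $\log\kappa^{-1}=2L+2\log\ell^{-1}$ and $\ell\log\ell^{-1}\le1$. By (9), (16) and Markov's inequality,

$$\mathbb P(\Sigma>s+1)\le\mathbb P(\Sigma^{(T)}>s)+\mathbb P(\Sigma-\Sigma^{(T)}>1)\le C\,\mathrm{Pe}^{\,p+C\ell}e^{-(\theta-C\ell)s}.$$

Apply this bound to a pair $(p',\theta')$ with $p'<p$ and $\theta<\theta'<\gamma(p')$. For small $\ell$, integration against $e^{\theta s}ds$ proves the proposition. ∎

### 3.2. One-trajectory method for the lower bound

The variance keeps accumulating while the backward kernel $\pi_{s,t}(\cdot,x)$ is narrower than $\ell$. The next statement guarantees this from bounds on the stretching along a single path. It holds for each fixed velocity path.

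**Proposition 4.** *Let $r\ge0$ and $G\ge n$, and suppose that*

$$\int_0^n\|u_t\|_{C^2}\,dt\le G,\qquad\|A_{s,t}\|\le Ge^{r(t-s)}\quad(0\le s\le t\le n). \tag{17}$$

*If $G\to\infty$ and $G^5e^{rn}/\mathrm{Pe}\to0$, then the variance at time $n$ and position $x_n$ satisfies $\Sigma\ge(1-o(1))n$. The error is uniform over paths satisfying (17).*

*Proof.* The kernel $\pi_{n-\tau,n}(\cdot,x_n)$ is the density of $\Xi_\tau$, where

$$d\Xi_\tau=-u_{n-\tau}(\Xi_\tau)\,d\tau+\sqrt{2\kappa}\,dB_\tau,\qquad\Xi_0=x_n.$$

Lift to $\mathbb R^2$ and put $\zeta_\tau=\Xi_\tau-x_{n-\tau}$. The linearized equation has propagator $A_{n-\tau,n-\tau'}^{-1}$ from $\tau'$ to $\tau$. A matrix in $SL_2$ has the same norm as its inverse, so this propagator has norm at most $Ge^{r(\tau-\tau')}$.

Let $B^*=\sup_{\tau\le n}|B_\tau|$. Duhamel's formula for $\zeta-\sqrt{2\kappa}B$ gives

$$|\zeta_\tau|\le\sqrt{2\kappa}B^*+\int_0^\tau Ge^{r(\tau-\tau')}\|u_{n-\tau'}\|_{C^2}\big(\sqrt{2\kappa}B^*+|\zeta_{\tau'}|^2\big)\,d\tau'.$$

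The event $B^*\le G$ has probability at least $1-C/G$. On this event, the function $w(\tau)=\sup_{\tau'\le\tau}e^{-r\tau'}|\zeta_{\tau'}|$ satisfies

$$w\le3\sqrt\kappa\,G^3+G^2e^{rn}w^2.$$

Eventually $12\sqrt\kappa\,G^5e^{rn}<1$, because $\sqrt\kappa\le1/\mathrm{Pe}$. Since $w$ is continuous and $w(0)=0$, it cannot reach $6\sqrt\kappa\,G^3$. Thus

$$\sup_{\tau\le n}|\zeta_\tau|\le6\ell\,G^3e^{rn}/\mathrm{Pe}=o(\ell).$$

By (8) and continuity of $c$, it follows that $Q_{s,n}(x_n)=1-o(1)$ uniformly for $s\in[0,n]$. Earlier times contribute a nonnegative amount. ∎

**Proposition 5.** *Let $\mathrm{Pe}\to\infty$.*

*(i) For each $\varepsilon>0$, $\mathbb P\big(\Sigma\ge(1-\varepsilon)L/\lambda_1\big)\to1$.*

*(ii) Fix $r\in[0,\lambda_1)$ and $\varepsilon>0$. If $n\to\infty$ and $n^5e^{rn}/\mathrm{Pe}\to0$, then eventually*

$$\mathbb P\big(\Sigma\ge(1-\varepsilon)n\big)\ge e^{-(H(r)+\varepsilon)n}.$$

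*Proof.* The flow preserves area, so $x_n$ is uniform and independent of $u$. It can therefore serve as the observation point.

First, control of one vector gives control of the whole matrix. In the moving frame $(v_t,v_t^\perp)$, the matrix $A_{s,t}$ is upper triangular. Its diagonal entries are $e^{\pm(S_t-S_s)}$, and its remaining entry is

$$\int_s^te^{S_t-2S_\tau+S_s}\;v_\tau\cdot\big(\nabla u_\tau+\nabla u_\tau^T\big)(x_\tau)\,v_\tau^\perp\,d\tau.$$

Consequently, for $r\ge0$,

$$\sup_{t\le n}|S_t-rt|\le D\quad\Longrightarrow\quad\|A_{s,t}\|\le2e^{4D}(1+\Gamma_n)\,e^{r(t-s)}\quad(s\le t\le n). \tag{18}$$

(i) Apply Chernoff's bound and (10) with small positive and negative $p$. Since $\gamma'(0)=\lambda_1$, the Borel–Cantelli lemma gives $S_j/j\to\lambda_1$ almost surely along the integers. The increments $\Gamma_{j+1}-\Gamma_j$ are stationary and integrable, so $\sup_{t\le n}|S_t-\lambda_1t|=o(n)$.

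Take $n=(1-\varepsilon/2)L/\lambda_1$, $r=\lambda_1$ and $G=\mathrm{Pe}^{\varepsilon/12}$, assuming $\varepsilon<1$. By (18) and Markov's inequality, (17) holds with probability tending to one. Proposition 4 applies.

(ii) Let $r'=\gamma'(p)$ with $p\in(0,2)$, and let $\delta>0$. By (10), for $z\in K$ and $s>0$,

$$\mathbb E_z\big[e^{-pS_N};\,|S_N-r'N|\ge\delta N\big]\le Ce^{-s\delta N}\Big(e^{(sr'-\gamma(p+s))N}+e^{(-sr'-\gamma(p-s))N}\Big).$$

For small $s$, this is $o(e^{-\gamma(p)N})$. Subtract it from (11), and use $H(r')=\gamma(p)-pr'$. For all large $N$,

$$\inf_{z\in K}\mathbb P_z\big(|S_N-r'N|<\delta N,\ Z_N\in K\big)\ge2e^{-(H(r')+3\delta)N}.$$

Take $\delta$ small, and fix an $N$ for which this holds at both $r'=r+2\delta$ and $r'=r-2\delta$. Add to each of the two events the requirement $\int_0^N\|u_t\|_{C^2}dt\le M$. By (5), for large $M$ this costs at most the factor $2$, uniformly on $K$.

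Start in $K$ and prescribe one of these events on each successive block. Use $r+2\delta$ when $S_t-rt\le0$ at the start of the block, and $r-2\delta$ otherwise. Then $|S_t-rt|\le3\delta N$ at block endpoints. At all times, $|S_t-rt|\le3\delta N+M+rN$.

By the Markov property and continuity of $H$, all $\lceil n/N\rceil$ prescriptions are met with probability at least $e^{-(H(r)+\varepsilon)n}$, provided $\delta$ is small and $n$ is large. On this event, (18) gives (17) with $G=Cn$. Proposition 4 completes the proof. ∎

### 3.3. The one-point distribution

**Proposition 6 (main result).** *Let $\ell\to0$ and $\mathrm{Pe}\to\infty$. Then $g/\sqrt L$ converges in law to $\mathcal N(0,\chi/\lambda_1)$. If also $h/\sqrt L\to\infty$ and $h\le\mathrm{Pe}^{1/6}$, then*

$$\frac{-\log\mathbb P\big(|g|>\sqrt\chi\,h\big)}{L\,J(h/L)}\longrightarrow1.$$

*Proof.* Take $\chi=1$. By Proposition 3, $\mathbb P(\Sigma>sL)\to0$ whenever $s>p/\gamma(p)$ for some $p\in(0,1)$. This ratio tends to $1/\lambda_1$ as $p\to0$. With Proposition 5(i), it follows that $\Sigma/L\to1/\lambda_1$ in probability. This proves the central limit theorem.

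Conditional Gaussianity gives two inequalities:

$$\mathbb P(|g|>h)\le2e^{-h\sqrt{2\theta}}\,\mathbb Ee^{\theta\Sigma}, \tag{19}$$

$$\mathbb P(|g|>h)\ge\mathbb P(\Sigma\ge s)\,e^{-(1+o(1))h^2/(2s)}\qquad\text{if }h^2/s\to\infty. \tag{20}$$

By (2), $J(a)\sim\lambda_1a^2/2$ as $a\to0$, and $J(a)\sim a\sqrt{2\gamma(1)}$ as $a\to\infty$. After passing to a subsequence, assume that $h/L\to a\in[0,\infty]$.

*Case $0<a<\infty$.* Proposition 3 and (19), optimized over $p$ and $\theta$, give

$$\liminf-L^{-1}\log\mathbb P(|g|>h)\ge J(a).$$

Since $\gamma'(0)>0$ and $\gamma'(1)=0$, the maximum defining $J(a)$ is attained at some $p\in(0,1)$. At that point,

$$r:=\gamma'(p)=\sqrt{2\gamma(p)}/a\in(0,\lambda_1).$$

Use Proposition 5(ii) with $n=(1-\varepsilon)L/r$, apply (20), and let $\varepsilon\to0$. This gives

$$\limsup-L^{-1}\log\mathbb P(|g|>h)\le\frac{H(r)}r+\frac{a^2r}2=\frac{\gamma(p)}r-p+\frac{a^2r}2=J(a).$$

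*Case $a=\infty$.* Proposition 3 and (19), with $\theta$ close to $\gamma(1)$, give

$$-\log\mathbb P(|g|>h)\ge(1-o(1))\,h\sqrt{2\gamma(1)}.$$

For the converse, use Proposition 5(ii) with $r=0$ and $n=h/\sqrt{2\gamma(1)}$. This is allowed because $h\le\mathrm{Pe}^{1/6}$. As $\varepsilon\to0$, the total exponent in (20) becomes

$$n\gamma(1)+\frac{h^2}{2n}=h\sqrt{2\gamma(1)}.$$

*Case $a=0$.* Fix $s>1/\lambda_1$. By Proposition 3 with small $p$, there is a fixed $\theta_0>0$ such that eventually $\mathbb Ee^{\theta_0\Sigma}\le e^{\theta_0sL}$. Jensen's inequality gives $\mathbb Ee^{\theta\Sigma}\le e^{\theta sL}$ for all $\theta\in[0,\theta_0]$.

Take $\sqrt{2\theta}=h/(sL)$ in (19). Then $\mathbb P(|g|>h)\le2e^{-h^2/(2sL)}$. Proposition 5(i) and (20) give the matching lower bound. ∎

## 4. Consequences for the Tail Slope and for Large-Scale Sources

### 4.1. The critical exponential moment

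Take $\chi=1$ and the limit of Proposition 6. For fixed real $y$,

$$\frac1L\log\mathbb Ee^{yg}\longrightarrow\begin{cases}p,&y^2=2\gamma(p)\text{ with }0\le p<1,\\ \infty,&y^2>2\gamma(1).\end{cases}$$

Indeed, $\mathbb Ee^{yg}=\mathbb Ee^{y^2\Sigma/2}$, and the case $y=0$ is trivial. In the first line, the upper bound follows from Proposition 3 with an exponent slightly larger than $p$. The lower bound follows from Proposition 5(ii) with $r=\gamma'(p)$ and $n=(1-\varepsilon)L/r$, since $(\gamma(p)-H(r))/r=p$. The second line follows by taking $r=0$ and $n=L^2$.

### 4.2. Comparison with white-in-time stirring

An isotropic linear flow that is white in time has $\gamma(p)=\lambda_1p(2-p)/2$. Substitution in (2) gives

$$J(a)=\sqrt{1+\lambda_1a^2}-1.$$

This is the square-root law of the physics literature [10, 11, 17]. For a Navier–Stokes velocity, Proposition 6 replaces the parabola with the actual moment Lyapunov function. The tail slope is then $\sqrt{2\gamma(1)/\chi}$, where $\gamma(1)=H(0)$ is the cost per unit time of suppressing stretching along one path.

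### 4.3. Sources of fixed size

Exponential tails persist when $\ell\le1/4$ is fixed and $\kappa\to0$. For $L\ll h\le\mathrm{Pe}^{1/6}$,

$$\sqrt{2c_1}-o(1)\le-\frac1h\log\mathbb P\big(|g|>\sqrt\chi\,h\big)\le\sqrt{2\gamma(1)}+o(1).$$

The right inequality holds because Section 3.2 does not require small $\ell$. For the left one, (9) and $\Sigma^{(T)}\le T$ give $\mathbb P(\Sigma>T+1)\le C\kappa^{-2}e^{-c_1T}$. Hence $\mathbb Ee^{\theta\Sigma}\le C_\theta\kappa^{-2}$ for $\theta<c_1$, and (19) applies.

## 5. Discussion and Conclusions

The predicted one-point law of a forced scalar in the Batchelor regime has been proved for two-dimensional stochastic Navier–Stokes advection. The variance of the core, the crossover function and the exponential slope are all determined by $\gamma$ on $[0,1]$. Neither the curvature of the flow nor the return of separated particles changes them. Returns contribute only the factor $e^{C\ell T}$ in (16).

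The result has three limitations.

- **Range of amplitudes.** The asymptotics are logarithmic, and the exponent $1/6$ has not been optimized. Some upper limit on $h$ is necessary. Indeed, $Q_{s,t}(x)\le\|\pi_{s,t}(\cdot,x)-1\|_{L^2}^2$, so (7) and Poincaré's inequality give $\Sigma\le C/\kappa$. At fixed $\kappa$, the far tail is therefore sub-Gaussian.
- **Size of the source.** The exact slope is obtained as $\ell\to0$. For a source of fixed size, the exponential bounds of Section 4.3 need not match.
- **The flow.** The proof uses (A1)–(A4) and the geometry of $SL_2$. Degenerate forcing of the fluid and three-dimensional flows are not covered.

## Appendix A. The Moment Lyapunov Function

The proof of Proposition 1 follows the Krein–Rutman approach to Feynman–Kac operators; see [12]. Small $p$ was treated for this model in [4].

On the Banach lattice of Borel functions with norm $\sup|f|/V$, define

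$$\mathcal Tf(z)=\mathbb E_z\big[e^{-pS_1}f(Z_1)\big].$$

By (5), $\mathcal TV\le CV^b$.

*Compactness.* Let $|f|\le V$ and $s\in(0,1)$. By the Markov property and (A1), $\mathcal Tf(z)=\mathbb E_z[e^{-pS_s}f_s(Z_s)]$ for some $f_s$ with $|f_s|\le CV$. Applying (A1) to $V^2$ gives

$$\big|\mathcal Tf-P_s(f_s1_{K_{R'}})\big|\le C(s+1/R')V^2.$$

The kernel $P_s=P_{s/2}P_{s/2}$ is a product of strong Feller kernels, so it is continuous in total variation [19]. The functions $\mathcal Tf$ are therefore equicontinuous on every $K_R$. They are also bounded by $CV^b$. The Arzelà–Ascoli theorem shows that $\mathcal T$ is compact.

*Positivity.* The measures $P_1(z,\cdot)$ are mutually equivalent. Indeed, if one of them charges a set $E$, then $P_{1/2}(\cdot,E)$ is positive on a nonempty open set. By (A2), that set is reached from every state.

Thus, for $f\ge0$, either $\mathcal Tf\equiv0$ or $\mathcal Tf$ has a positive lower bound on each $K_R$. The second alternative holds for $f=1_K$, since $\mu(V\le R_0)>0$. In particular, the spectral radius $\rho$ of $\mathcal T$ is positive.

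The Krein–Rutman theorem gives a nonzero $\psi\ge0$ with $\mathcal T\psi=\rho\psi$. Every such $\psi$ has a positive lower bound on each $K_R$ and satisfies $\psi\le CV^b$.

*The two bounds.* These properties imply $\mathcal TV\le(\rho/2)V+C\psi$. Iteration gives

$$\mathcal T^nV\le(\rho/2)^nV+C\rho^n\psi. \tag{21}$$

This proves (10), with $\gamma(p):=-\log\rho$. On $K$,

$$C^{-1}\rho^n\le\mathcal T^n\psi\le CR^b\,\mathcal T^n1_{K_R}+CR^{b-1}\mathcal T^nV.$$

For large $R$, the last term is at most half the left side, by (10). Since $\mathcal T1_K\ge C_R^{-1}1_{K_R}$, inequality (11) follows.

*Analyticity.* Let $f$ be a real eigenfunction for $\rho$. By (21), $|f|\le C\psi$. Put $s=\sup f/\psi$. If the nonnegative eigenfunction $s\psi-f$ were nonzero, the same argument would give $\psi\le C(s\psi-f)$. This contradicts the definition of $s$, so $f=s\psi$.

The bound $\|\mathcal T^n\|\le C\rho^n$ excludes a Jordan block. Hence $\rho$ is isolated and algebraically simple.

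By (10), (11) and Hölder's inequality, $\gamma$ is concave, and therefore continuous. By (5), $p\mapsto\mathcal T$ is entire in operator norm. Perturbation theory for simple eigenvalues [20] now shows that $\gamma$ is real analytic.

*Identification.* Integration of (10) and (11) gives

$$\mathbb E\int_{\mathbb P^1}|A_nv|^{-p}dv\asymp e^{-\gamma(p)n}.$$

For $A\in SL_2$, the map $v\mapsto Av/|Av|$ has Jacobian $|Av|^{-2}$. Also, $A$ and $A^{-1}$ have the same singular values. Hence $\int|Av|^{-p}dv=\int|Av|^{p-2}dv$, which gives the classical symmetry $\gamma(p)=\gamma(2-p)$.

For $|p|<1$, this integral is comparable to $\|A\|^{-p}$. This identifies $\gamma$ with the limit in (2) on $[0,1)$. The case $p=1$ follows by letting $p\uparrow1$ in

$$\big(\mathbb E\|A_n\|^{-p}\big)^{1/p}\le\mathbb E\|A_n\|^{-1}\le\mathbb E\|A_n\|^{-p}.$$

Jensen's inequality gives $\gamma(p)\le p\lambda_1$ for $|p|<1$. Since $\gamma(0)=0$, it follows that $\gamma'(0)=\lambda_1$. Finally, $\gamma(2)=0$ and $\lambda_1>0$, so $\gamma$ is not affine. An analytic concave function that is not affine is strictly concave. ∎

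## Appendix B. The Two-Particle Estimate at the Sharp Rate

This appendix proves Proposition 2. Fix $\theta'$ with $\theta<\theta'<\gamma(q)$, recalling that $\gamma(q)=\gamma(p)$.

Let $x_t$ be the deterministic trajectory from $y$. Choose lifts such that $r_0=y'-y$ has length $d_0$. The linearized separation is

$$\bar r_t=A_tr_0+\sqrt{2\kappa}\int_0^tA_{s,t}\,d(B'_s-B_s).$$

The process $(u_t,x_t,\bar r_t)$ is Markov. Inequality (12) also holds with $\bar r_t$ or $A_tr_0$ in place of $d_t$. Hence, if $e$ and $e'$ are any two of $d_t$, $|\bar r_t|$ and $|A_tr_0|$, the mean value theorem gives

$$|W(e)-W(e')|\le2Y^3\,\frac{|e-e'|}{\langle r_0\rangle}\,W(r_0). \tag{22}$$

*Step 1: a bound independent of the initial separation.* Let $n\ge1$. Given $u$, the vector $\bar r_n$ is Gaussian with covariance

$$4\kappa\int_0^nA_{s,n}A_{s,n}^T\,ds\succeq4\kappa e^{-2\Gamma_1}A_{1,n}A_{1,n}^T.$$

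Its component in some direction therefore has standard deviation at least $2\sqrt\kappa\,e^{-\Gamma_1}\|A_{1,n}\|$. Since $q>1$,

$$\int_{\mathbb R}(\kappa+s^2)^{-q/2}ds=C\kappa^{(1-q)/2}.$$

The conditional mean of $W(\bar r_n)$ is thus at most $C\kappa^{-q/2}e^{\Gamma_1}\|A_{1,n}\|^{-1}$. Apply (10) with exponent $1$ on $[1,n]$, and (5) on $[0,1]$. Since $\theta'<\gamma(1)$,

$$\mathbb E_{u,y,y'}\big[V(u_n)W(\bar r_n)\big]\le C\kappa^{-q/2}e^{-\theta'n}V(u). \tag{23}$$

This also holds for $n=0$.

*Step 2: separations above the diffusive scale.* By (10), choose an integer $N_1$ such that

$$\mathbb E_z\big[e^{-qS_{N_1}}V(u_{N_1})\big]\le\tfrac14e^{-\theta'N_1}V(u)\qquad\text{for all }z.$$

Suppose that $|r_0|\ge M\sqrt\kappa$, where $M\ge1$. Then $|r_0|^{-q}\le2W(r_0)$. Gronwall's inequality gives $|\bar r_{N_1}-A_{N_1}r_0|\le\sqrt\kappa\,Y$, with $Y$ taken at horizon $N_1$. By (22) and (5),

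$$\mathbb E_{u,y,y'}\big[V(u_{N_1})W(\bar r_{N_1})\big]\le\Big(\tfrac12e^{-\theta'N_1}+\frac{C_{N_1}}M\Big)V(u)W(r_0).$$

Fix $M$ so large that the bracket is at most $e^{-\theta'N_1}$.

Let $\tau$ be the first nonnegative multiple of $N_1$ at which $|\bar r_\tau|<M\sqrt\kappa$. Along multiples of $N_1$, the process $e^{\theta't}V(u_t)W(\bar r_t)$, stopped at $\tau$, is a supermartingale. At time $\tau$, one has $\kappa^{-q/2}\le C_MW(\bar r_\tau)$. Applying (23) from time $\tau$ gives, for every multiple $N$ of $N_1$,

$$\mathbb E_{u,y,y'}\big[V(u_N)W(\bar r_N)\big]\le C_Me^{-\theta'N}V(u)W(r_0).$$

The constant $C_M$ does not depend on $N$. Fix $N$ such that $C_Me^{-\theta'N}\le\frac14e^{-\theta N}$.

*Step 3: the nonlinear error.* On $[0,N]$, both lifted particles stay within $Y\langle r_0\rangle$ of $x_t$. Let $r_t$ be their lifted difference. Taylor's formula and Gronwall's inequality give

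$$|r_N-\bar r_N|\le C_NY^3\langle r_0\rangle^2\sup_{t\le N}\|u_t\|_{C^2}.$$

Also $\big|d_N-|r_N|\big|\le2|r_N|^2$, because the two distances agree when $|r_N|\le1/2$. By (22) and the second bound in (5),

$$\mathbb E_{u,y,y'}\big[V(u_N)\,|W(d_N)-W(\bar r_N)|\big]\le C_NV(u)\,\langle r_0\rangle W(r_0).$$

For every $\delta>0$, one has $\langle r_0\rangle W(r_0)\le\delta W(r_0)+\delta^{1-q}$. Choose $\delta$ with $C_N\delta\le\frac14e^{-\theta N}$, and add the estimate of Step 2. ∎
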